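# A counterexample to Joyce's conjecture on counting associative submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joyce conjectured that the associative rational homology spheres in a tamed almost $G_2$-manifold can be counted by a superpotential which is deformation invariant up to a change of variables. We disprove this on a simply connected twisted connected sum, and also arbitrarily $C^0$-close to torsion-free $G_2$-structures. We construct a path of tamed structures and find all its associative integral cycles, singular ones included, of at most twice the least area. Exactly one unobstructed 3-sphere is born along the path, from a branched double cover, and nothing else changes. The proof combines a $U(1)$-reduction, which we show is forced, with a blow-up argument for two-valued maps.

## 1. Introduction

A basic question about associative submanifolds is whether they can be counted in a way that survives deformations of the $G_2$-structure. The difficulty is that their number changes when they degenerate. Donaldson and Scaduto [11] proposed to study these transitions in an adiabatic limit, where associatives become graphs. Esfahani and Li [13] constructed the local model at a trivalent vertex by a $U(1)$-reduction. We use a different $U(1)$-reduction to address the counting problem itself.

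The setting is that of Donaldson and Segal [12] and Joyce [16]. Let $X$ be a closed oriented 7-manifold. A closed positive 4-form $\psi$ determines a $G_2$-structure, and hence associative 3-planes. A closed positive 3-form $\phi$ *tames* $\psi$ if it is positive on these planes, and $(X,\phi,\psi)$ is then a *tamed almost $G_2$-manifold*. An *associative cycle* is a nonzero compactly supported integral 3-cycle $T$ whose tangent planes are almost all associative. Its *area* is $T(\phi)$.

Let $\Lambda_{>0}$ be the maximal ideal of the Novikov ring in a variable $q$, and let $\mathcal U=\operatorname{Hom}(H_3(X;\mathbb Z),1+\Lambda_{>0})$. For generic $\psi$, Joyce [16, §7] proposes a superpotential
$$\Phi_\psi:\mathcal U\to\Lambda_{>0},\qquad \Phi_\psi(\vartheta)=\sum_{\beta}GW_{\psi,\beta}\,q^{[\phi]\cdot\beta}\,\vartheta(\beta).$$
It is a sum over trees whose vertices are labelled by connected immersed associative rational homology spheres, and $\beta$ is their total class. An embedded $N$ on its own has weight $\pm|H_1(N;\mathbb Z)|$. A general tree contributes a product of such weights, symmetry factors, and a linking number for each edge. The signs and self-linking numbers are defined by spectral flow [16, §3], so they are constant in families of embedded unobstructed associatives.

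**Conjecture 1** (Joyce [16, Conjecture 1.1]). *Suppose generic forms $\psi,\psi'$ are joined by a path of tamed structures with $[\phi]$ fixed. Then $\Phi_{\psi'}=\Phi_\psi\circ\Upsilon$ for a quasi-identity morphism $\Upsilon:\mathcal U\to\mathcal U$.*

We will only use that $\Upsilon$ maps $\mathcal U$ to itself.

**Theorem 1.** *Conjecture 1 is false. It fails*

1. *on a simply connected twisted connected sum, which admits metrics of holonomy $G_2$;*
2. *for each $\varepsilon>0$, on the product of a circle with a suitable quintic threefold, with $\phi$ torsion-free and the whole path within $\varepsilon$ of $*\phi$ in $C^0$.*

This follows from a complete list of the associative cycles of small area.

**Theorem 2** (Birth of a single sphere). *In each of these two settings there are a tamed structure $(\phi,\psi)$ and a class $\alpha\in H_3(X;\mathbb Z)$ of area $a>0$ with the following property. Every $C^0$-neighbourhood of $\psi$ contains a closed form $\psi_\varnothing$ and a smooth path of closed forms $\psi_\lambda$, $\lambda\in[0,1]$, such that:*

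* *(a) $\psi_\varnothing$ has no associative cycle of area at most $2a$.*
* *(b) There are disjoint embedded 3-spheres $N_1,\dots,N_n$ in the class $\alpha$ which are associative and unobstructed for every $\psi_\lambda$.*
* *(c) For $\lambda\le 2/3$, the associative cycles of area at most $2a$ are the $N_i$ and the $N_i+N_j$. For $\lambda>2/3$ there is exactly one more. It is an unobstructed embedded 3-sphere $P_\lambda$ in the class $2\alpha$, and $P_\lambda\to 2N_1$ as $\lambda\downarrow 2/3$.*
* *(d) For $\psi_\varnothing$, and for $\psi_\lambda$ with $\lambda\neq2/3$, these lists persist under all $C^\infty$-small closed perturbations, with each sphere replaced by its small deformation.*

Joyce points out that multiple covers are essential to his conjecture and poorly understood [16, §7.2(F)]. Doan and Walpuski [10, §4] argue that associatives can collapse to multiple covers in generic one-parameter families, and that this should affect their count. That is the mechanism we use. He [14] constructed branched deformations of special Lagrangians, and Bera [3] studied transitions through conical singularities. For holomorphic curves, bifurcation from multiple covers was analysed by Taubes [18] and by Bai and Swaminathan [1].

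A bifurcation alone does not contradict Conjecture 1. Other associatives could appear at the same time and compensate for it. Moreover, if $\Phi_\psi$ has a nonzero term of smaller area, a change of variables can absorb the jump. Parts (c) and (d) exclude the first possibility, and part (a) deals with the second.

**Remark 1.** The induced metric on $N_i$ does not depend on $\lambda$. So no weight for $2N_i$ that depends only on the intrinsic geometry of $N_i$ can repair the count. This is consistent with the proposal of Doan and Walpuski [10], whose weights depend on the normal Dirac operator.

**Plan of the paper.** Section 2 fixes the ambient structures and collects the measure theory we need. In Section 3 we introduce $U(1)$-invariant models on $S^3\times\mathbb C^2$, show that their associative cycles of degree at most two are invariant, and find them all. Section 4 shows that an associative cycle collapsing to a double sphere produces a two-valued harmonic spinor, and proves vanishing theorems for such spinors. In Section 5 we insert the models into a closed manifold without creating other associatives, and prove both theorems. The Appendix constructs the two ambient manifolds.

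## 2. Preliminaries: ambient spaces and currents

**$G_2$-structures.** Let $\phi_\psi$ be the 3-form determined by $\psi$. We identify oriented planes with unit 3-vectors. On an associative plane $\Pi$, the form $\iota_w\psi$ vanishes for all $w$, and $\iota_w\phi_\psi$ vanishes for $w\perp\Pi$. A closed associative is *unobstructed* if the linearized equation, which is elliptic of index zero, has trivial kernel. It then persists, locally uniquely, under small changes of $\psi$.

**Lemma 1.** *Let $\eta(\xi)=1$ on a 7-dimensional vector space. Let $\Omega$ be a complex volume form and $\omega$ a positive $(1,1)$-form on the quotient by $\xi$. Then $\psi=\frac12\omega^2-\eta\wedge\operatorname{Im}\Omega$ is positive. There are $c_1,c_2>0$ such that every associative plane satisfies*
$$\eta\wedge\omega(\Pi)=c_1|\xi^\top|^2,\qquad \operatorname{Re}\Omega(\Pi)=c_2|\xi^\perp|^2,\qquad \operatorname{Im}\Omega(\Pi)=0 .$$
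*The associative planes with $\xi^\perp=0$ are those spanned by $\xi$ and a complex line. Those with $\xi^\top=0$ are the special Lagrangian planes in $\ker\eta$.*

*Proof.* Rescale $\eta$ and $\Omega$ by reciprocal factors so that $(\omega,\Omega)$ is an $SU(3)$-structure, and rescale $\xi$ accordingly. Then $\phi_\psi=\eta\wedge\omega+\operatorname{Re}\Omega$, $\iota_\xi\phi_\psi=\omega$ and $\iota_\xi\psi=-\operatorname{Im}\Omega$. The claims follow from the two vanishing properties above. ∎

**Lemma 2.** *(i) Suppose a ball $B_\rho(p)$ is 2-bi-Lipschitz to a Euclidean ball, and that on it $|\phi|\le K$ and $\phi\ge1/K$ on associative planes. Then an associative cycle through $p$ has area at least $c(K)\rho^3$ in this ball.*

*(ii) Let $\phi$ tame $\psi$ on a closed manifold, and let $\psi_k\to\psi$ uniformly. Then $\psi_k$-associative cycles of bounded area subconverge to a $\psi$-associative cycle. The mass measures converge, and the supports converge in Hausdorff distance.*

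*Proof.* Let $M(r)$ be the mass in $B_r(p)$. Taming, $d\phi=0$ and the isoperimetric inequality give $M\le C(M')^{3/2}$, which proves (i). In (ii) the masses are bounded, so Federer–Fleming compactness applies. The identity $\|T_k\|=T_k\llcorner\phi_{\psi_k}$ and lower semicontinuity of mass show that the limit is calibrated and that the measures converge. Part (i) then gives convergence of supports. ∎

**The standard tube.** Use coordinates $z\in S^3\subset\mathbb C^2$ and $v=(x,y)\in\mathbb C^2$, and let $N=\{v=0\}$. The *degree* of a 3-cycle is its degree over $S^3$. Set
$$\eta=\sigma_1=\operatorname{Im}(\bar z_1dz_1+\bar z_2dz_2),\qquad \zeta=\sigma_2+i\sigma_3=z_1dz_2-z_2dz_1 .$$
The $\sigma_i$ form an orthonormal coframe with $d\sigma_i=2\sigma_{jk}$. Here $\sigma_{jk}=\sigma_j\wedge\sigma_k$ and $(i,j,k)$ is cyclic. Let $e_i$ be the dual frame, and
$$\bar Z=e_2+ie_3=2(z_1\partial_{\bar z_2}-z_2\partial_{\bar z_1}).$$
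A function has *weight* $k$ if $e_1f=ikf$. If $f$ has weight $k$ and $\bar Zf=0$ weakly, then $f$ is a homogeneous holomorphic polynomial of degree $k$. In particular $f=0$ unless $k$ is a nonnegative integer.

Let $\omega_1=\frac i2(dx\wedge d\bar x+dy\wedge d\bar y)$ and $\omega_2-i\omega_3=dx\wedge dy$. Write $\omega_i=\langle I_i\cdot,\cdot\rangle$, so that $I_1I_2=-I_3$. The standard structure is
$$\psi_*=\tfrac12\omega_1^2+\sum\sigma_{jk}\wedge\omega_i,\qquad \phi_*=\sigma_{123}+\sum\sigma_i\wedge\omega_i .$$
For a 4-form $\psi$, define $B_\psi(z,v)\in\mathbb C^2$ by $\langle B_\psi,w\rangle=\psi(e_1,e_2,e_3,w)$. Suppose the vectors $e_i+p_i$, with $p_i\in\mathbb C^2$ and $|p|\le1$, span a $\psi$-associative plane. Expanding $\iota_w\psi|_\Pi=0$ gives
$$\sum I_ip_i+B_\psi=O\big(|\psi-\psi_*||p|+|p|^3\big).\tag{1}$$

We call a sphere *standard* for a closed form $\psi$ if it has a tubular chart in which $\psi=\psi_*$ at the points of $N$. Then $B_\psi=A(z)v+O(|v|^2)$, and $A$ is symmetric because $d\psi=0$. We call $A$ the *potential*. The deformation operator is
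$$D_A=\sum I_ie_i+A,\qquad D_0(x,y)=(ie_1x-Z\bar y,\ ie_1y+Z\bar x).\tag{2}$$
We write $\operatorname{diag}(\mu_1,\mu_2)$ for the map $(x,y)\mapsto(\mu_1x,\mu_2y)$.

**Two-valued maps.** We use Almgren's two-valued $W^{1,2}$ maps $u=\{u_1,u_2\}$ from $S^3$ to $\mathbb C^2$. Integrals of expressions in $u$ are summed over both sheets. We need four facts.

* (Q1) The chain rule and the Rellich and Sobolev theorems hold, so $u\in L^6$. On almost every Hopf circle, the sheets can be chosen to be $W^{1,2}$ functions of period $4\pi$ [7].
* (Q2) If a 2-form $\beta$ on $S^3\times\mathbb C^2$ is homogeneous of degree two under dilations of $\mathbb C^2$, then $d\beta$ integrates to zero over the graph of $u$. This is Stokes' theorem for Lipschitz graphs [8], combined with Lipschitz truncation [7].
* (Q3) The functional $\int|D_Au|$ is lower semicontinuous under weak $W^{1,2}$ convergence, since its integrand is convex in the gradient [6].
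* (Q4) Let $T$ be an integral current without boundary in $B_4\times\mathbb R^4$, of degree two over $B_4\subset\mathbb R^3$, with small cylindrical excess $\mathcal E$. Over $B_3$, outside a set of measure at most $C\mathcal E$, it is the graph of a two-valued map with Lipschitz constant at most $C$. No minimality is required [9, section "Lipschitz approximation"].

We call a potential $A$ *rigid* if $u=0$ is the only two-valued $W^{1,2}$ map whose sheets satisfy $D_Au_j=0$ almost everywhere. A standard sphere with rigid potential is unobstructed.

## 3. Dimensional reduction and the local models

### 3.1 The setup

Fix $m\in\{0,\frac12\}$. Let $\xi$ generate the action
$$(z,x,y)\mapsto(e^{it}z,\ e^{imt}x,\ e^{-i(2+m)t}y),\qquad t\in\mathbb R/4\pi\mathbb Z .$$
Let $H(z,x)$ be a smooth real invariant function. When $m=\frac12$, the element $t=2\pi$ acts by $v\mapsto-v$, so $H$ is even in $x$. Write $H_x$ for its complex derivative, and set
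$$Dx=dx-imx\eta,\qquad Dy=dy+i(2+m)y\eta,\qquad \nu=\tfrac12\operatorname{Im}(\bar xDx+\bar yDy),$$
$$\Omega_m=\zeta\wedge Dx\wedge Dy,\qquad \Omega=\zeta\wedge Dx\wedge(Dy-H_x\bar\zeta).$$
The forms $\nu,\Omega_m,\Omega$ are invariant and annihilate $\xi$. From $d\zeta=2i\eta\wedge\zeta$ one finds $d\Omega_m=0$. Also
$$\operatorname{Im}\Omega=\operatorname{Im}\Omega_m-\sigma_{23}\wedge dH,\qquad \operatorname{Re}\Omega=\operatorname{Re}\Omega_m+2\sigma_{23}\wedge\operatorname{Im}(H_xDx).\tag{3}$$
Our model is
$$\begin{aligned}\psi_{m,H}&=\tfrac12(\sigma_{23}+d\nu)^2-\eta\wedge\operatorname{Im}\Omega\\&=d\Big(\nu\wedge(\sigma_{23}+\tfrac12d\nu)+\operatorname{Im}(y\,\eta\wedge\zeta\wedge dx)-H\sigma_{123}\Big).\end{aligned}\tag{4}$$
Let $\nabla$ denote derivatives in $v$. If $\nabla H=0$ along $N$, then $N$ is standard with potential
$$A_m+\nabla^2H,\qquad A_m=\operatorname{diag}(m,-2-m).$$

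In this section we work on $W=\{|v|<r_0\}$, and assume that $r_0$, $|\nabla H|$ and $|\nabla^2H|$ are at most a small absolute constant $\varepsilon_0$. Then $\psi_{m,H}$ is close to $\psi_*$. Put $\nu_i=\frac12\omega_i(v,dv)$. The closed form $\sigma_{123}-\sum d(\sigma_i\wedge\nu_i)$ is close to $\phi_*$, so it tames $\psi_{m,H}$. Hence every associative cycle in $W$ has positive degree.

The form $\Omega$ defines a complex structure $J$ on $TW/\xi$. Decomposition by type gives $\frac12(\sigma_{23}+d\nu)^2=\frac12\omega^2+\eta'\wedge\operatorname{Im}\Omega$, with $\omega$ a positive $(1,1)$-form and $\eta'(\xi)=0$. So Lemma 1 applies, with the 1-form $\eta-\eta'$. Let $\mathcal C$ be the set of oriented planes spanned by $\xi$ and a complex line.

### 3.2 Circle invariance

Use the metric $\sum\sigma_i^2+|Dx|^2+|Dy|^2$. For an oriented plane $\Pi$, put
$$t=\operatorname{dist}(\xi,\Pi),\qquad s=\operatorname{dist}(\Pi,\mathcal C),\qquad E=\big|\sigma_{23}|_\Pi\big|-\sigma_{123}(\Pi)\ge0 .$$

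**Lemma 3.** *Either $E\le Ct^2$ or $\big|\sigma_{23}|_\Pi\big|\le Cs^2$. For associative planes, $s\le Ct$ and $E\le Ct^2$.*

*Proof.* We may assume $s$ is small. Then $\Pi$ has a positive basis $\xi+n,f_1,f_2$, with $n,f_1,f_2\in\ker\eta$ and
$$|n|\le Ct\le C's,\qquad |f_1|=1,\qquad f_2=Jf_1+O(s).$$
Consider
$$V=\sigma_{23}(f_1,f_2)(\xi+n)+\sigma_{23}(f_2,n)f_1+\sigma_{23}(n,f_1)f_2 .$$
Up to a common factor bounded above and below, $|V|=\big|\sigma_{23}|_\Pi\big|$ and $\eta(V)=\sigma_{123}(\Pi)$. Let $b=|\zeta(f_1)|$. Since $\zeta$ has type $(1,0)$,
$$\eta(V)=b^2+O(bs),\qquad |V-\eta(V)\xi|\le Ct(b+s).$$
If $b$ exceeds a large multiple of $s$, then $|V|-\eta(V)\le|V-\eta(V)\xi|^2/2\eta(V)\le Ct^2$. Otherwise $|V|\le Cs^2$.

An associative plane with $t$ small is spanned by $\xi^\top$, a vector $f\perp\xi$, and $\xi^\top\times f$, all taken in the $G_2$-metric. So $s\le Ct$. ∎

**Lemma 4.** *Every integral 3-cycle $T$ in $W$ of degree $d\in\{1,2\}$ satisfies*
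$$|T(\operatorname{Re}\Omega)|\le C\varepsilon_0\int E\,d\|T\|.$$

*Proof.* The form $\operatorname{Re}\Omega_m$ is closed and vanishes on $N$, so it is exact. By (3), $T(\operatorname{Re}\Omega)=T(\sigma_{23}\wedge\beta)$ with $\beta=2\operatorname{Im}(H_xDx)$.

Slice $T$ by the Hopf projection $W\to S^2$, which pulls the area form back to $\sigma_{23}$. Almost every slice $T_p$ is an integral 1-cycle with $T_p(\eta)=2\pi d$. Put $E_p=\mathbf M(T_p)-2\pi d$. The coarea formula gives $\int_{S^2}E_p=\int E\,d\|T\|$.

The flow of $\xi$ identifies a double cover of the fibre over $p$ with $(\mathbb R/4\pi\mathbb Z)\times B_{r_0}$. There $\beta$ is pulled back from $B_{r_0}$, and $|\beta|+|d\beta|\le C\varepsilon_0$. Let $e$ be the unit tangent of $T_p$. The lifted slice projects to a cycle in $B_{r_0}$ of mass at most $2\ell$, where $\ell=\int\sqrt{1-\eta(e)^2}\,d\|T_p\|$. The bounds on $\beta$ and the isoperimetric inequality give
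$$|T_p(\beta)|\le C\varepsilon_0\min(\ell,\ell^2).$$
By Cauchy–Schwarz, $\ell^2\le2(2\pi d+E_p)E_p$. Hence $\min(\ell,\ell^2)\le CE_p$, and we integrate over $p$. ∎

**Proposition 1.** *Almost all tangent planes of an associative cycle in $W$ of degree at most two lie in $\mathcal C$.*

*Proof.* Lemmas 1, 3 and 4 give $c\int t^2\le T(\operatorname{Re}\Omega)\le C\varepsilon_0\int t^2$. So $t=0$ when $\varepsilon_0$ is small. ∎

### 3.3 The reduced equation

Let $T$ be an associative cycle of degree two in $W$. A cycle of degree one is treated by doubling it. Since $\sigma_{123}\ge0$ on $\mathcal C$, the slices of $T$ over points of $S^3$ are nonnegative. They define a bounded measurable two-valued map $u$, with $u_j=(x_j,y_j)$.

For a holomorphic polynomial $p(x,y)$ of degree at most two, write $[p]=p(u_1)+p(u_2)$. On planes in $\mathcal C$ we have $\zeta\wedge Dx=\zeta\wedge(Dy-H_x\bar\zeta)=0$. Test $\partial T=0$ against $fp\,\sigma_{23}$ and $fp\,\eta\wedge\zeta$, where $f\in C^\infty(S^3)$. This gives, weakly,
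$$e_1[p]=[\xi p],\qquad \bar Z[p]=2[H_x\,\partial_yp].\tag{5}$$

When $m=\frac12$, let $\ell_c=c_1z_1+c_2z_2$ for $c\in\mathbb C^2$, and define
$$h(c)=\frac1{2\pi^2}\int_{S^3}H\big(z,\sqrt{\ell_c(z)}\big).$$

**Lemma 5.** *Let $u\in L^6$ satisfy (5).*

*(i) If $m=0$ and $H=H(x)$, then $u$ is constant, with values $(x_j,0)$ for critical points $x_j$ of $H$.*

*(ii) If $m=\frac12$, then $u_2=-u_1$. Either $u=0$, or $x_j^2=\ell_c$ for a critical point $c\ne0$ of $h$. In the second case $c$ determines $u$.*

*Proof.* (i) The functions $[x]$ and $[x^2]$ have weight zero and are killed by $\bar Z$, so $x_1,x_2$ are constant. Integrate the second equation of (5) over $S^3$, with $p=(x-x_2)y$ if $x_1\ne x_2$, and $p=y$ otherwise. This gives $H_x(x_1)=0$, and likewise $H_x(x_2)=0$. Now $[y]$ and $[y^2]$ are killed by $\bar Z$ and have negative weight, so they vanish.

(ii) The functions $[x]$ and $[y]$ have nonintegral weight, so $u_2=-u_1$. Next, $[x^2]=2\ell_c$ for some $c$. If $c=0$, then $x=0$ and $H_x=0$ along $u$, so $[y^2]=0$ as before.

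Suppose $c\neq0$. The function $w=x_jy_j$ has weight $-2$ and satisfies
$$\bar Zw=2xH_x .\tag{6}$$
The right side is bounded and depends only on $c$. Thus $w$ is determined by $c$, and it is Hölder continuous by elliptic regularity on $\mathbb{CP}^1$.

The function $w$ vanishes on the circle $\ell_c=0$. Otherwise $|y|^6\ge C^{-1}|\ell_c|^{-3}$ near that circle, which is not integrable. Cutting off near the circle now shows that, for every $c'\in\mathbb C^2$,
$$\bar Z(w\ell_{c'}/\ell_c)=2xH_x\ell_{c'}/\ell_c$$
weakly on all of $S^3$. Therefore
$$dh(c)[c']=\frac1{2\pi^2}\operatorname{Re}\int xH_x\,\ell_{c'}/\ell_c=0.\qquad∎$$

The map $u$ determines the part of $T$ on which $\sigma_{123}>0$. Suppose an associative cycle $T_0$ has the same slices, and has $\sigma_{123}>0$ almost everywhere. Then $T-T_0$ is the remaining part of $T$. It has associative tangent planes and degree zero, so $T=T_0$. In particular we obtain the following.

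**Proposition 2.** *For $m=0$ and $H=H(x)$, the associative cycles of degree at most two in $W$ are sums of the spheres $S^3\times\{(x_j,0)\}$ over critical points $x_j$ of $H$.*

### 3.4 Birth of a sphere

Take $m=\frac12$. Fix a smooth compactly supported $\chi_1\ge0$ on $[0,\infty)$ such that $s\chi_1(s)=s-s^2$ on $[0,\frac12]$, and $-\frac23<(s\chi_1)'\le0$ on $[\frac12,\infty)$. For small $\kappa,\delta>0$, put $\chi(s)=\chi_1(s/\delta^2)$, $g(s)=s\chi(s)$, and
$$H^\lambda=\kappa\Big(-\tfrac12|x|^2+\lambda\,\chi(|x|^2)\operatorname{Re}(x^2\bar z_1)\Big),\qquad\lambda\in[0,1].\tag{7}$$
We have $|\nabla^2H^\lambda|\le C\kappa$, independently of $\delta$.

**Proposition 3.** *Let $\kappa$ be small and $\delta\ll r_0$. For $\lambda\le\frac23$, the associative cycles of degree at most two in $W$ are $N$ and $2N$. For $\lambda>\frac23$ there is exactly one more. It is an unobstructed embedded 3-sphere $P_\lambda\subset\{|v|\le C\delta\}$ of degree two, and it tends to $2N$ as $\lambda\downarrow\frac23$.*

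*Proof.* **Step 1 (Critical points).** For normalized measure on $S^3$, the variable $t=|z_1|$ has density $2t\,dt$. Let $r=|c|$, and compute in unitary coordinates adapted to $\ell_c$. We obtain
$$h(c)=\kappa\Big(-\frac r3+\lambda G(r)\frac{\operatorname{Re}c_1}{r}\Big),\qquad G(r)=2\int_0^1g(rt)t^2dt>0 .\tag{8}$$
The nonzero critical points are $c=(\pm r,0)$ with $\pm\lambda G'(r)=\frac13$. The minus sign is impossible, because $g'>-\frac23$ gives $G'>-\frac13$. For the plus sign,
$$\lambda G'(r)-\tfrac13=2r^{-4}\int_0^r\big(\lambda g'(s)-\tfrac23\big)s^3ds .$$
If $\lambda\le\frac23$, this is negative. If $\lambda>\frac23$, the integrand changes sign exactly once, from positive to negative, and the integral tends to $-\infty$. So there is a unique zero $r_\lambda$, and $G''(r_\lambda)<0$. Thus $c=(r_\lambda,0)$ is a nondegenerate maximum of $h$. Also $r_\lambda\le C\delta^2$, and $r_\lambda\to0$ as $\lambda\downarrow\frac23$.

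**Step 2 (The sphere).** Let $r=r_\lambda$. The submanifold $\Sigma_c=\{x^2=\ell_c\}$ of $S^3\times\mathbb C$ is the 3-sphere $\{|x|^4/r^2+|z_2|^2=1\}$. On it, $t=|z_1|=|x|^2/r$ is smooth. Put
$$F(t)=\kappa r\int_0^t\big(s^2-2\lambda g'(rs)s^3\big)ds,\qquad y=\frac{F(t)}{xz_1z_2}.$$
The critical point equation says that $F(1)=0$. Hence $F=t^3(1-t^2)F_1(t)$ with $F_1$ smooth, and
$$y=r^{-2}F_1(t)\,\bar x^3\bar z_2$$
is smooth on $\Sigma_c$, of size $O(\sqrt r)$. Let $P=P_\lambda$ be its graph.

The function $w=xy$ has weight $-2$ and satisfies $\bar Zw=-F'(t)/t=2xH_x$. So the tangent planes of $P$ lie in $\mathcal C$ where $x\neq0$, and then everywhere by continuity. Thus $P$ is associative. Lemma 5 and the paragraph after it show that there are no other cycles.

**Step 3 (Jacobi fields are invariant).** Let $n$ lie in the kernel of the deformation operator of $P$, and put $P^\epsilon=\exp(\epsilon n)$. Its tangent planes are within $O(\epsilon^2)$ of associative planes and within $O(\epsilon)$ of $\mathcal C$. We return to the notation $t,E$ of Section 3.2.

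As a function on the Grassmannian, $\operatorname{Re}\Omega$ has zero differential along $\mathcal C$. Lemma 1 therefore gives $\operatorname{Re}\Omega\ge C^{-1}t^2-C\epsilon^3$ on $P^\epsilon$. Since $\sigma_{123}>0$ almost everywhere on $P$, the second alternative of Lemma 3 occurs only on a set of measure $o(1)$. By Lemma 4,
$$C^{-1}\int_{P^\epsilon}t^2\le C\varepsilon_0\int_{P^\epsilon}t^2+o(\epsilon^2).$$
To first order, $t$ is comparable to $\epsilon|\mathcal L_\xi n|$. Hence $\mathcal L_\xi n=0$.

**Step 4 (Invariant Jacobi fields vanish).** Now $P^\epsilon$ is invariant, so its tangent planes are within $O(\epsilon^2)$ of $\mathcal C$. Linearize the identity
$$\eta\wedge\zeta\wedge d(x^2-\ell_c)=2x\,\eta\wedge\zeta\wedge dx=O(\epsilon^2)\quad\text{on }P^\epsilon .$$
The function $f=n(x^2-\ell_c)$ then satisfies $\eta\wedge\zeta\wedge df=0$ and $\xi f=if$ on $\Sigma_c$. So it extends to a weighted homogeneous holomorphic function on $\mathbb C^2_{x,z_2}$. It is therefore a combination of $x^2$ and $z_2$, that is, $f=\ell_{c'}$ for some $c'$. Thus $n$ is tangent to a family of invariant graphs over $\Sigma_{c+\epsilon c'}$.

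Let $\mathcal F$ be the integral of the primitive in (4) over a submanifold. Its first variation in the direction $n'$ is $\int\iota_{n'}\psi_{m,H}$, which is $O(\epsilon^2)$ on $P^\epsilon$. So $n$ lies in the kernel of the Hessian of $\mathcal F$ at $P$.

On an invariant graph over any $\Sigma_{\tilde c}$, the first two terms of the primitive vanish. Hence $\mathcal F=-4\pi^2h(\tilde c)$ there. Nondegeneracy of $h$ gives $c'=0$.

Modulo tangent vectors, we are left with $n=\dot y\,\partial_y$. Since $H$ is independent of $y$, the remaining equation linearizes to $\eta\wedge\zeta\wedge d\dot y=0$. So $\dot y$ is holomorphic of negative weight, and it vanishes. ∎

## 4. Two-valued spinors and collapse

### 4.1 Vanishing theorems

Let $u$ be a two-valued solution of $D_Au=0$, and put $b_i=I_ie_iu$. Then $b_1+b_2+b_3=-Au$. Apply (Q2) to
$$d(\sigma_i\wedge\nu_i)=2\sigma_{jk}\wedge\nu_i-\sigma_i\wedge\omega_i .\tag{9}$$
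Since $\omega_i(e_ju,e_ku)=-\langle b_j,b_k\rangle$ and $\omega_i(u,e_iu)=-\langle u,b_i\rangle$, we get $\int\langle b_j,b_k\rangle=\int\langle u,b_i\rangle$. Expanding $|b_1+b_2+b_3|^2$ now gives
$$\int|du|^2=\int\langle A(A+2)u,u\rangle .\tag{10}$$

The same relations give $\int\langle b_1-u,b_2+b_3\rangle=0$. By (2), $\langle(x,-y),b_2+b_3\rangle=-\operatorname{Re}\bar Z(xy)$, which also integrates to zero. Combining the two, we find for every real $m$
$$\int\langle b_1+A_mu,\ b_1+Au\rangle=0 .\tag{11}$$

**Lemma 6.** *The following potentials are rigid.*

* *(a) Any $A$ with eigenvalues in $[-2,0)$.*
* *(b) $\operatorname{diag}(\mu_1,\mu_2)$, with $0<\mu_1<\frac12$ and $-\frac52\le\mu_2\le-2$.*
* *(c) $A_0+\nabla^2H$, where $H(x)$ is a nondegenerate real quadratic form with $\|\nabla^2H\|<\frac12$.*
* *(d) $A_{1/2}+\nabla^2H^\lambda|_N$, for small $\kappa$ and $\lambda\ne\frac23$.*

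*In case (d), $D_A$ has no single-valued kernel for any $\lambda\in[0,1]$.*

*Proof.* (a) By (10), $du=0$. Then $Au=0$, so $u=0$.

(b) On each Hopf circle, expand the sheets in the modes $e^{ikt}$, $k\in\frac12\mathbb Z$. Take $m=\frac14$ in (11). The modes contribute
$$(k-\tfrac14)(k-\mu_1)|x_k|^2+(k+\tfrac94)(k-\mu_2)|y_k|^2 .$$
The first coefficient is positive and the second is nonnegative, so $x=0$. By (2), $\bar Zy=0$ and $e_1y=i\mu_2y$. Thus $[y]$ and $[y^2]$ are holomorphic of negative weight, and $y=0$.

(c), (d) Take $m=0$ or $\frac12$ respectively. In case (d), let $H$ be the quadratic part of $H^\lambda$. Along a Hopf circle write each sheet as $u(e^{it}z)=R_t\hat u(t)$, where $R_t$ is the action of Section 3.1 on $\mathbb C^2$. Since $H$ is invariant, (11) becomes
$$\int|\hat u'|^2+\langle i\hat u',\nabla^2H(z)\hat u\rangle=0 .$$
In the second term we may subtract the mean of $\hat u$ on each circle. Wirtinger's inequality for period $4\pi$ bounds that term by $2\|\nabla^2H\|\int|\hat u'|^2$. Hence $\hat u'=0$. When $m=\frac12$ we have $R_{2\pi}=-1$, so a single-valued solution vanishes.

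Equation (2) now reads $\bar Zx=0$ and $\bar Zy=2H_x$, so $u$ satisfies (5). Lemma 5(i) proves (c). In case (d), formula (8) holds with $G(r)=r/2$. So $h$ has no nonzero critical point unless $\lambda=\frac23$, and Lemma 5(ii) applies. ∎

### 4.2 The blow-up argument

**Proposition 4.** *Let $N$ be standard for $\psi$, and let $\psi_k\to\psi$ uniformly, with $|B_{\psi_k}|\le C|v|$. Let $T_k$ be $\psi_k$-associative cycles of degree two whose supports converge to $N$ but do not lie in $N$. Then*
$$\rho_k=\Big(\int|v|^2d\|T_k\|\Big)^{1/2}\to0 .$$
*If $\rho_k^{-1}B_{\psi_k}(z,\rho_kv)\to A(z)v$ locally uniformly, then $A$ is not rigid.*

Cycles of degree one are again covered by doubling.

*Proof.* We use the product metric. Let $\tau=\big|dv|_\Pi\big|$ be the tilt of a plane. Let $\epsilon_k\to0$ bound $|v|+|\psi_k-\psi_*|$ on the support of $T_k$.

**Step 1 (Excess).** A $\psi_*$-associative plane satisfies $\sum\sigma_i\wedge\omega_i=1-\sigma_{123}\ge c\tau^2$. Fix a small $\tau_0$. For large $k$, a similar lower bound holds on the tangent planes of $T_k$ with $\tau\ge\tau_0$.

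The tangent planes with $\tau<\tau_0$ are positively oriented graphs. On them
$$\sum\sigma_i\wedge\omega_i=\tfrac12\sigma_{123}\cdot\Big(|p|^2-\big|\textstyle\sum I_ip_i\big|^2\Big).$$
By (1), we therefore have $\sum\sigma_i\wedge\omega_i\ge c\tau^2-C|v|^2$ on all tangent planes of $T_k$. By (9), the integral of the left side is at most $C\int|v|\tau$. Hence
$$\int\tau^2\,d\|T_k\|\le C\rho_k^2 .\tag{12}$$
Also $1-\sigma_{123}\le C\tau^2$, so $\mathbf M(T_k)\le4\pi^2+C\epsilon_k^2\mathbf M(T_k)$. The masses are thus bounded, and $\rho_k\to0$.

**Step 2 (A nonzero limit).** Cover $S^3$ by finitely many coordinate balls. By (12), the cylindrical excess over each is $O(\rho_k^2)$. By (Q4), $T_k$ is the graph of a uniformly Lipschitz two-valued map $w_k$ outside a bad set of measure $O(\rho_k^2)$. The mass of $T_k$ over the bad set is also $O(\rho_k^2)$. After projecting the values to a ball, we have $|w_k|\le\epsilon_k$.

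The maps $u_k=w_k/\rho_k$ are bounded in $W^{1,2}$. A subsequence converges weakly, and strongly in $L^2$. The limits agree on overlaps and define $u$ on $S^3$. The bad sets and the Jacobian error change $\int|v|^2d\|T_k\|$ by only $O(\epsilon_k^2\rho_k^2)$. Hence $\int|u|^2=1$.

**Step 3 (The equation).** The bad set and the set where $\tau\ge\tau_0$ have measure $O(\rho_k^2)$. There $|D_Au_k|\le C/\rho_k$, so they contribute $O(\rho_k)$ to $\int|D_Au_k|$. By (1), the rest contributes at most
$$\frac C{\rho_k}\int\big(\epsilon_k|dw_k|+|dw_k|^2\big)+\int\big|\rho_k^{-1}B_{\psi_k}(z,\rho_ku_k)-Au_k\big| .$$
The first term tends to zero by (12). So does the second, by locally uniform convergence, linear growth and the $L^2$ bound on $u_k$. By (Q3), $D_Au=0$. ∎

## 5. The global construction

Let $Q=\{w\in\mathbb C^4:\sum w_i^2=1\}$, and let $S\subset Q$ be the real sphere. The Appendix provides, in each setting of Theorem 1, a tamed almost $G_2$-manifold with the following properties.

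> **(★)** There is an open set $S^1\times U\subset X$, with $U=Q\cap\{|w|<R\}$ and $R>1$, on which
> $$\psi=\tfrac12\omega^2-d\theta\wedge\operatorname{Im}\Omega .$$
> Here $\omega$ is an $SO(4)$-invariant Kähler form, and $\Omega$ is an invariant holomorphic volume form which is real and positive on $S$. The class $[S^1\times S]\in H_4(X;\mathbb R)$ is nonzero. With $\alpha=[S]$ and $a=\int_S\phi$, every associative cycle of area at most $2a$ lies in $S^1\times U$.

Rescale $\psi,\omega,\Omega,\theta$ by constants, so that $S$ is the unit sphere and $\Omega|_S$ is its volume form. This does not change the associatives. Every modification below can be made arbitrarily $C^0$-small, so all the forms are tamed by $\phi$.

We call a closed form *clean* if there are disjoint standard spheres $N_i$ in the class $\alpha$, with rigid potentials, such that its only associative cycles of area at most $2a$ are the $N_i$ and the $N_i+N_j$.

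### 5.1 Changing the germ along a sphere

**Lemma 7.** *Let $\psi$ be clean, and let $N$ be one of its spheres. Let $\psi'$ be a closed form near $N$ which is standard in the same chart. Suppose their potentials are joined by a smooth path $A^s$, $s\in[0,1]$, of rigid potentials. Then there is a clean form with the same spheres, arbitrarily $C^0$-close to $\psi$, which equals $\psi'$ near $N$ and equals $\psi$ outside a small tube.*

*Proof.* Put $q^s=\frac12\langle(A^s-A^0)v,v\rangle$. The closed form $\psi'-\psi-\sigma_{123}\wedge dq^1$ vanishes along $N$. Its value on $(e_1,e_2,e_3,w)$ is $O(|v|^2)$. The radial homotopy formula gives a primitive $\beta$ with
$$\beta=O(|v|^2),\qquad\beta(e_1,e_2,e_3)=O(|v|^3).$$
Choose cutoffs $s_k(r)\in[0,1]$, equal to 1 near $r=0$ and to 0 for $r\ge1/k$, with $|rs_k'|\le1/k$. Evaluate them at $r=|v|$, and set
$$\psi_k=\psi+\sigma_{123}\wedge d\big(q^{s_k}\big)+d(s_k\beta).$$
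This form is closed, equals $\psi'$ near $N$, and converges uniformly to $\psi$. It satisfies
$$B_{\psi_k}=A^{s_k(|v|)}v+O\big(|v|/k+|v|^2\big).$$

Suppose infinitely many $\psi_k$ have an additional cycle of area at most $2a$. By Lemma 2, these cycles concentrate near the spheres of $\psi$. Their parts near spheres other than $N$ are $\psi$-associative, and so are multiples of those spheres. The part near $N$ thus has degree at most two and does not lie in $N$.

Take $\rho_k$ as in Proposition 4, and pass to a subsequence with $s_k(\rho_k)\to s$. The bound on $rs_k'$ gives $\rho_k^{-1}B_{\psi_k}(z,\rho_kv)\to A^sv$ locally uniformly. This contradicts the rigidity of $A^s$. ∎

### 5.2 Proof of Theorem 2

**Step 1 (Cycles near the vanishing sphere).** For a function $\gamma(\theta)$, consider the closed form
$$\tfrac12\omega^2-d\theta\wedge\operatorname{Im}\Omega',\qquad\Omega'=(1+i\gamma(\theta))\Omega,\tag{13}$$
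on $S^1\times U$. We claim that its associative cycles are sums of spheres $\{\theta_j\}\times S$ with $\gamma(\theta_j)=0$.

Let $T$ be such a cycle. The form $d\theta\wedge\omega$ is exact, and it is nonnegative on $T$ by Lemma 1. Hence the tangent planes of $T$ lie in $\ker d\theta$ and are special Lagrangian for $\Omega'$.

We now use the standard moment map argument. Let $K\in\mathfrak{so}(4)$ have Hamiltonian $\mu$. Since $d\iota_K\Omega=0$ and $d\theta$ vanishes on $T$,
$$0=T\big(d(\mu\,\iota_K\operatorname{Im}\Omega')\big)=T(d\mu\wedge\iota_K\operatorname{Im}\Omega').$$
On a special Lagrangian plane the integrand is a nonzero multiple of $|K^\perp|^2$, of fixed sign. So every $K$ is tangent to $T$. All orbits other than $S$ have dimension five, and therefore $T$ lies in $S^1\times S$.

Since $d\theta$ vanishes on $T$, the current $T\llcorner f(\theta)$ is a cycle for every smooth $f$. The constancy theorem, applied to its projection to $S$, shows that $T$ is a sum of slices. Such a slice is associative exactly when $\gamma=0$ on it. This proves the claim.

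Take $\gamma=0$ and use (★). All $\psi$-associative cycles of area at most $2a$ then lie in $S^1\times S$. By Lemma 2, those of any $C^0$-nearby form lie in a fixed smaller tube $S^1\times U'$.

Since $[S^1\times S]\ne0$, the form $d\theta\wedge\operatorname{Re}\Omega$ extends from $S^1\times U'$ to a closed form on $X$. Subtract a small multiple of it from $\psi$. The result $\psi_\varnothing$ has the form (13) on the smaller tube, with $\gamma$ a nonzero constant. This proves (a).

**Step 2 (A clean form).** Instead let $\gamma$ be a small sine function with two zeros. Then $\gamma\,d\theta\wedge\operatorname{Re}\Omega$ is exact. By cutting off its primitive, we obtain a closed form near $\psi$ which equals (13) on $S^1\times U'$. Its cycles of area at most $2a$ are sums of two spheres $N^\pm$, at which $\gamma'=\pm\epsilon$. We show that these are standard with rigid potentials.

Use the normal coordinates $f=\theta-\theta_\pm$ and $s_i$, where $\partial_{s_i}=Je_i$ along $S$. At the points of $S$,
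$$\omega=\sum\sigma_i\wedge ds_i,\qquad\Omega=\bigwedge(\sigma_i+i\,ds_i).$$
The group $G_2$ is transitive on oriented orthonormal associative frames. So a constant isometry $\mathbb R^4\cong\mathbb C^2$ makes $N^\pm$ standard.

Put $\mathbf s=\sum s_i\sigma_i$. A closed form which vanishes at the points of $S$ has purely horizontal components of order $|s|^2$. Hence
$$\omega(e_j,e_k)=-d\mathbf s(e_j,e_k)+O(|s|^2)=-2s_i+O(|s|^2),\qquad \operatorname{Im}\Omega(e_1,e_2,e_3)=O(|s|^2).$$
The potential is therefore $A(f,s)=(\pm\epsilon f,-2s)$. The equation $D_Au=0$ reads
$$\operatorname{div}\mathbf s\pm\epsilon f=0,\qquad *d\mathbf s+df=0 .$$
For a two-valued solution, (Q2) applied to $f\,d\mathbf s$ gives $df=0$. Applied to $f*\mathbf s$, it then gives $f=0$. Now (10) gives $du=0$, so $Au=0$ and $u=0$. Our form is clean.

**Step 3 (Changing the sign of the potential).** Fix a Morse function $M$ on $\mathbb C$, equal to $\frac12|x|^2$ near $0$ and to $-\frac12|x|^2$ for $|x|\ge1$. Fix $\kappa$ so small that Section 3 and Lemma 6 apply to $\kappa M$ and to (7).

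The potential of $N^-$ and $\operatorname{diag}(-\kappa,-2)$ both lie in the convex set of Lemma 6(a). By Lemma 7, we may assume that our clean form equals $\psi_{0,H}$ on a small tube $|v|<r_0$ about $N^-$, with $H=-\frac\kappa2|x|^2$.

Let $H'=\kappa\delta^2M(x/\delta)$. Let $\varrho(y)$ be a cutoff, equal to 1 for $|y|\le r_0/4$ and supported in $|y|\le r_0/2$. Add the exact form
$$\sigma_{123}\wedge d\big(\varrho\,(H'-H)\big),\tag{14}$$
which has size $O(\delta)$. For small $\delta$, Lemma 2 confines the cycles of area at most $2a$ to a neighbourhood of $N^+$ and to the tube $|v|<r_0/4$. Near $N^+$ nothing has changed. In that tube the form is exactly $\psi_{0,H'}$, so Proposition 2 applies.

Thus $N^-$ is replaced by one sphere for each critical point of $M$. The form $\psi_{0,0}$ is invariant under translations in $x$, so these spheres are standard. Their potentials are rigid by Lemma 6(c). The new form is clean, and the sphere $N_1$ at $x=0$ has potential $\operatorname{diag}(\kappa,-2)$.

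**Step 4 (The path).** By Lemma 6(b), the segment from $\operatorname{diag}(\kappa,-2)$ to $\operatorname{diag}(\frac12-\kappa,-\frac52)$ consists of rigid potentials. Lemma 7 gives a clean form $\psi_0$ which equals $\psi_{1/2,H^0}$ on a tube about $N_1$. With a cutoff $\varrho$ for this tube and a new $\delta$ in (7), define
$$\psi_\lambda=\psi_0+\sigma_{123}\wedge d\big(\varrho\,(H^\lambda-H^0)\big).$$
As $\delta\to0$, these forms converge to $\psi_0$, uniformly in $\lambda$ and on $X$. The confinement argument of Step 3 applies again, and Proposition 3 gives (c). The last sentence of Lemma 6 gives (b).

**Step 5 (Stability).** For $\psi_\varnothing$, part (d) follows from Lemma 2. Let $\lambda\ne\frac23$, and let $\psi_k'\to\psi_\lambda$ smoothly. The spheres $N_i$, and $P_\lambda$ if it exists, deform to unobstructed $\psi'_k$-associatives.

Suppose each $\psi_k'$ has a cycle $T_k$ of area at most $2a$ that is not on the deformed list. By Lemma 2, a subsequence converges to a cycle in (c).

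If the limit is $P_\lambda$, it has multiplicity one. The $T_k$ have mean curvature bounded by $C|d\phi_{\psi'_k}|$. Allard's theorem and elliptic regularity make them smooth graphs converging to $P_\lambda$. This contradicts local uniqueness.

Otherwise $T_k$ splits into parts of degree at most two near the $N_i$. Choose charts, converging to the standard ones, in which the deformed sphere is $\{v=0\}$. There $B_{\psi_k'}(z,0)=0$, and $B_{\psi_k'}\to B_{\psi_\lambda}$ smoothly. All the potentials of $\psi_\lambda$ are rigid, using Lemma 6(d) for $N_1$. By Proposition 4, each part is eventually a multiple of the deformed sphere. This is again a contradiction. ∎

### 5.3 Proof of Theorem 1

Apply Theorem 2 inside a convex $C^0$-neighbourhood of $\psi$ consisting of positive forms tamed by $\phi$. Choose generic closed forms $\psi_\varnothing',\psi_0',\psi_1'$ close to $\psi_\varnothing,\psi_0,\psi_1$. They are joined by paths of tamed structures. Suppose Conjecture 1 holds.

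By (a) and (d), every value of $\Phi_{\psi'_\varnothing}$ involves only powers of $q$ greater than $2a$. The conjecture implies the same for $\Phi_{\psi_0'}$ and $\Phi_{\psi_1'}$.

We now compare these two superpotentials directly, using the same auxiliary choices. Since $S^3$ is simply connected, parts (c) and (d) list all connected immersed associatives of area at most $2a$. They are the deformed $N_i$ and, for $\psi_1'$ only, the deformed $P_1$.

Join $\psi_0'$ to $\psi_1'$ by a path close to $\psi_\lambda$. By (b), the $N_i$ persist along it as disjoint embedded unobstructed spheres, close to their original positions. Their signs, linking numbers and self-linking numbers do not change. So the trees labelled by them contribute equally at both ends.

The only other tree of area at most $2a$ is the single vertex $P_1$, of weight $\pm1$. At the trivial character,
$$\Phi_{\psi_1'}(1)-\Phi_{\psi_0'}(1)=\pm q^{2a}+\text{higher powers of }q .$$
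This is a contradiction. ∎

## 6. Appendix: the two ambient manifolds

We verify (★) in each setting. The two constructions are independent, and either one suffices to disprove Conjecture 1.

**A twisted connected sum.** There are smooth quartic surfaces $K_\pm=\{f_\pm=0\}\subset\mathbb P^3$ whose Ricci-flat metrics, in the hyperplane classes, are related by a hyperkähler rotation [17, 5]. For quartics $g_\pm$ cutting out smooth curves on $K_\pm$, put
$$V_\pm=\{g_\pm+sf_\pm=0\}\subset\mathbb P^3\times\mathbb C_s .$$
The twisted connected sum $X$ of $S^1\times V_+$ and $S^1\times V_-$ is simply connected and admits metrics of holonomy $G_2$ [17, 5].

Take $g_+=g_0+tg_1$. Here $g_0$ is a general quartic singular at a point $p\in K_+$, and $g_1(p)\ne0$. The curve $K_+\cap\{g_+=0\}$ has one node for $t=0$, and is smooth for small $t\ne0$. Near $(p,0)$, the threefolds $V_+$ are the level sets of
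$$t=-(g_0+sf_+)/g_1 ,$$
which has a nondegenerate critical point there. Their residue volume forms $\Omega_t$ are the quotients by $dt$ of one holomorphic volume form.

Vey's isochore Morse lemma [19] gives coordinates $w$ in which this volume form is $dw_1\wedge\dots\wedge dw_4$, and $t$ is a locally invertible holomorphic function of $\sum w_i^2$. So $\Omega_t$ is $SO(4)$-invariant in these coordinates. Its period over the vanishing sphere is holomorphic in $t$, with a simple zero at $0$.

A Kähler form on a complex submanifold of a compact Kähler manifold extends to a Kähler form if its class is the restriction of a Kähler class [4]. Extend the Ricci-flat form on $K_\pm$ to $\mathbb P^3$ in this way. Add a Kähler form on $\mathbb C$ that is cylindrical at infinity. On the plus side, take a regularized maximum of potentials to make the sum flat on a small coordinate ball $B=\{|w|<\rho\}$. Restrict the result to $V_\pm$ and call it $\omega$.

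By Lemma 1, the form $d\theta\wedge\omega+\operatorname{Re}\Omega$ tames $\frac12\omega^2-d\theta\wedge\operatorname{Im}\Omega$ on $S^1\times V_\pm$. With the usual constant normalizations, these pairs converge exponentially to matching cylindrical torsion-free structures. The differences from the limits have exponentially decaying primitives. Cut these off at a fixed large distance, and glue.

This gives tamed structures on $X$ for small $t\ne0$. They extend smoothly to $t=0$ away from the circle of nodes. By Lemma 2(i), there is $a_0>0$, independent of $t$, such that every associative cycle of area less than $a_0$ lies in $S^1\times(V_+\cap B)$.

Choose $t$ with real positive period $a<a_0/2$. After rescaling $w$, the set $V_+\cap B$ is the required $U$. For nearby $t$ with nonreal period, $\int_{S^1\times S}\psi\neq0$. Hence $[S^1\times S]\ne0$, and (★) holds.

**A product near a torsion-free structure.** Let $Y_t$ be a smoothing, with smooth total space, of a quintic with one node. Hein and Sun [15, Appendix A] describe its Ricci-flat metric for small $t$ by gluing the Stenzel metric to the conical metric on $Y_0$; see also [2]. We use this description in the following form, after rescaling so that the vanishing sphere has fixed size.

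* The Calabi–Yau structures $(\omega_t,\Omega_t)$ converge smoothly on compact subsets of $Q$ to the $SO(4)$-invariant Stenzel structure.
* For every $\rho$ there is a compact subset of $Q$ outside which, for small $t$, all $\rho$-balls of $Y_t$ are 2-bi-Lipschitz to Euclidean balls.

Choose the phase of $\Omega_t$ so that its period $a$ over $S$ is positive. Let $\phi$ be the torsion-free structure on $X=S^1\times Y_t$. Fix $\rho$ so large that the bound in Lemma 2(i) exceeds $2a$, and take the circle longer than $2\rho$. Then there is $R$, independent of small $t$, such that for every form $C^0$-close to $*\phi$, all associative cycles of area at most $2a$ lie in $S^1\times U$.

On a slightly larger tube, compare $*\phi$ with the 4-form of the Stenzel product. Their difference is closed, tends smoothly to zero, and has zero integral over $S^1\times S$. It therefore has a small primitive. Cutting this off gives a closed form $\psi$ which equals the Stenzel form on $S^1\times U$, and which is as close to $*\phi$ as we wish for small $t$.

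Finally, the global closed form $d\theta\wedge\operatorname{Re}\Omega_t$ shows that $[S^1\times S]\neq0$. So (★) holds. ∎

## References

[1] S. Bai and M. Swaminathan, *Bifurcations of embedded curves and towards an extension of Taubes' Gromov invariant to Calabi–Yau 3-folds*, arXiv:2106.01206.

[2] A. O. Benabida, *Asymptotics for resolutions and smoothings of Calabi–Yau conifolds*, arXiv:2503.16702.

[3] G. Bera, *Deformations and desingularizations of conically singular associative submanifolds*, arXiv:2310.01741.

[4] D. Coman, V. Guedj and A. Zeriahi, *Extension of plurisubharmonic functions with growth control*, J. Reine Angew. Math. 676 (2013).

[5] A. Corti, M. Haskins, J. Nordström and T. Pacini, *$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds*, Duke Math. J. 164 (2015).

[6] C. De Lellis, M. Focardi and E. Spadaro, *Lower semicontinuous functionals for Almgren's multiple valued functions*, Ann. Acad. Sci. Fenn. Math. 36 (2011).

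[7] C. De Lellis and E. Spadaro, *$Q$-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011).

[8] C. De Lellis and E. Spadaro, *Multiple valued functions and integral currents*, Ann. Sc. Norm. Super. Pisa 14 (2015).

[9] C. De Lellis and E. Spadaro, *Regularity of area minimizing currents I: gradient $L^p$ estimates*, Geom. Funct. Anal. 24 (2014).

[10] A. Doan and T. Walpuski, *On counting associative submanifolds and Seiberg–Witten monopoles*, Pure Appl. Math. Q. 15 (2019).

[11] S. Donaldson and C. Scaduto, *Associative submanifolds and gradient cycles*, Surv. Differ. Geom. 24 (2022).

[12] S. Donaldson and E. Segal, *Gauge theory in higher dimensions, II*, Surv. Differ. Geom. 16 (2011).

[13] S. Habibi Esfahani and Y. Li, *On the Donaldson–Scaduto conjecture*, arXiv:2401.15432.

[14] S. He, *The branched deformations of the special Lagrangian submanifolds*, arXiv:2202.12282.

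[15] H.-J. Hein and S. Sun, *Calabi–Yau manifolds with isolated conical singularities*, Publ. Math. IHÉS 126 (2017).

[16] D. Joyce, *Conjectures on counting associative 3-folds in $G_2$-manifolds*, Proc. Sympos. Pure Math. 99 (2018), 97–160; arXiv:1610.09836.

[17] A. Kovalev, *Twisted connected sums and special Riemannian holonomy*, J. Reine Angew. Math. 565 (2003).

[18] C. H. Taubes, *Counting pseudo-holomorphic submanifolds in dimension 4*, J. Differential Geom. 44 (1996).

[19] J. Vey, *Sur le lemme de Morse*, Invent. Math. 40 (1977).
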